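\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{subsection}
\numberwithin{lemma}{subsection}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\newcommand{\rd}{{\rm d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Complex zeroes of Laplace eigenfunctions\\ on compact hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zelditch found the limiting distribution of the complex zeroes of Laplace
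eigenfunctions along a subsequence of density one. We prove that on a compact
real hyperbolic manifold of any dimension there are no exceptional
subsequences. The distribution of zeroes is controlled by a closed subset of
the frame bundle, and we show that this set has no gaps.

It follows that the eigenfunctions cannot be exponentially small on a set of
positive volume, and that the Donnelly--Fefferman bounds for their doubling
exponents and orders of vanishing improve from $O(\la)$ to $o(\la)$.
\end{abstract}

\section{Introduction}

Let $M=\Gamma\backslash\bH$ be a compact connected hyperbolic manifold of
dimension $d+1\ge2$, and let
\[
-\Delta u=\bigl(\la^2+\tfrac14d^2\bigr)u,\qquad \|u\|_{L^2(M)}=1,\qquad \la\ge1 .
\]
The function $u$ extends holomorphically to a complex neighbourhood of $M$ that
does not depend on $\la$. We ask how the zeroes of this extension are
distributed as $\la\to\infty$. The quantum unique ergodicity conjecture of
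Rudnick and Sarnak~\cite{RS} predicts one and the same answer for all sequences
of eigenfunctions. The prediction is known to be correct for:

\medskip\noindent
(a) a subsequence of density one in any orthonormal eigenbasis
(Zelditch~\cite{Z}).

\medskip\noindent
Zelditch's reasoning applies whenever the semiclassical measures of the
sequence have full support. Hence it also covers:

\medskip\noindent
(b) all eigenfunctions on surfaces (Dyatlov--Jin~\cite{DJ});

\medskip\noindent
(c) all eigenfunctions, provided that $M$ has no compact immersed totally
geodesic submanifold of dimension between $2$ and $d$ (Kim--Miller~\cite{KM},
building on Cohen~\cite{C});

\medskip\noindent
(d) Hecke eigenfunctions in the cases where arithmetic quantum unique
ergodicity is established (for instance, Lindenstrauss~\cite{L},
Shem-Tov--Silberman~\cite{SS}).

\medskip
For $d\ge2$, the condition in (c) excludes the arithmetic manifolds defined by
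quadratic forms, as well as the hybrids of Gromov and Piatetski-Shapiro. As far
as we know, on such manifolds it has not even been ruled out that some
eigenfunctions are of size $e^{-c\la}$ on a fixed ball. Here we treat every $M$
and every sequence of eigenfunctions.

We take the plan of the proof from the work of Borichev, Nishry and
Sodin~\cite{BNS} on Taylor series with pseudo-random and random coefficients.
They compare the function with a Fourier sum cut off by a Gaussian window. By
subharmonic compactness, crude lower bounds for such sums at sufficiently many
points determine the distribution of zeroes. In particular, it is the
\emph{support} of a spectral measure that matters, and not the measure itself.

In our setting the Gaussian window is applied to the boundary values of $u$.
The role of the spectrum is played by the set $\Sigma$ of frames at which the
result is not exponentially small, and the problem is to show that $\Sigma$ has
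no gaps. At this level of accuracy we are free to examine any point of
$\Sigma$, even one that carries no mass in the limit. We examine a typical
point of a largest totally geodesic piece of $\Sigma$, and show that $\Sigma$
must extend from it in all the transversal directions (see
Lemma~\ref{l:main} and Section~\ref{s:nogaps}).

\section{Main results}

\subsection{}
Put $[p,q]=p_0q_0-p_1q_1-\dots-p_{d+1}q_{d+1}$ on $\bC^{d+2}$, and realize $\bH$
as $\{p\in\bR^{d+2}\colon [p,p]=1,\ p_0>0\}$. The points
\[
\zeta=p\cos\tau+iq\sin\tau,\qquad 0\le\tau<\pi/2,
\]
where $p\in\bH$ and $q$ is a unit tangent vector at $p$, form a connected open
subset $\cT$ of the complex quadric $[\zeta,\zeta]=1$. The complex manifold
$M_\bC=\Gamma\backslash\cT$ is the \emph{Grauert tube} of $M$. The number
$\tau=\tau(\zeta)$ is a continuous function on $M_\bC$, and $M=\{\tau=0\}$. Every
eigenfunction extends holomorphically to $M_\bC$ (we recall why in
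\ref{ss:rep}), and we keep the notation $u$ for the extension.

Throughout, $(u_j)$ is a sequence of normalized, real or complex,
eigenfunctions with $\la_j\to\infty$. We often omit the index $j$.

\medskip\noindent{\bf Definition.}
The sequence $(u_j)$ has \emph{regular growth} if
\begin{equation}\label{eq:reg}
\frac{\log|u_j|}{\la_j}\longrightarrow\tau\qquad\text{in } L^1_{\rm loc}(M_\bC).
\end{equation}

Let $[Z_j]$ be the current of integration over the zero divisor of $u_j$ in
$M_\bC$. By the Poincar\'e--Lelong formula, \eqref{eq:reg} gives
\begin{equation}\label{eq:zeroes}
\frac1{\la_j}\,[Z_j]\longrightarrow\frac i\pi\,\partial\bar\partial\tau
\end{equation}
in the sense of currents. This is the limit found in~\cite{Z}.

\begin{theorem}\label{t:zeroes}
On a compact hyperbolic manifold, every sequence of eigenfunctions has regular
growth. In particular, its complex zeroes obey~\eqref{eq:zeroes}.
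\end{theorem}

Some assumption on the geometry is needed: the conclusion fails for the
highest weight harmonics on a round sphere.

\subsection{}
Theorem~\ref{t:zeroes} has consequences on the real manifold. Donnelly and
Fefferman~\cite{DF} proved, for every closed Riemannian manifold, that
\[
\sup_{B(p,2r)}|u|\le e^{C\la}\sup_{B(p,r)}|u| ,
\]
and that $u$ vanishes to order at most $C\la$. Both bounds are sharp on the
sphere. In negative curvature, Hezari~\cite{H} improved them along subsequences
of density one. We obtain an improvement for all eigenfunctions.

\begin{theorem}\label{t:real}
We have $\int_M\bigl|\log|u_j|\bigr|=o(\la_j)$. Consequently, for every
$\delta>0$,
\[
\|u_j\|_{L^2(E)}\ge e^{-o(\la_j)}
\]
uniformly over measurable sets $E\subset M$ of volume at least $\delta$.
\end{theorem}

\begin{theorem}\label{t:doubling}
Uniformly in $p\in M$ and $r>0$,
\[
\sup_{B(p,2r)}|u_j|\le e^{o(\la_j)}\sup_{B(p,r)}|u_j| .
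\]
In particular, the largest order of vanishing of $u_j$ on $M$ is $o(\la_j)$.
\end{theorem}

\subsection{}
All three theorems come from one statement about the spectrum $\Sigma$, which
is defined in~\ref{ss:spec}. In microlocal language, $\Sigma$ is the analytic
microsupport of the sequence, lifted to the frame bundle.

\begin{theorem}\label{t:gaps}
The spectrum of any sequence of eigenfunctions is the whole frame bundle.
\end{theorem}

That subexponential lower bounds suffice for equidistribution of zeroes was
also noted, for modular forms, by Lester, Matom\"aki and
Radziwi{\l}{\l}~\cite{LMR}. The idea of playing gaps in the stable direction
against gaps in the unstable one belongs to the fractal uncertainty
method~\cite{BD,DJ}. Unipotent rigidity was combined with that method by
Athreya, Dyatlov and Miller~\cite{ADM} and in~\cite{KM}. We do not use a
fractal uncertainty principle. In its place we prove a uniqueness lemma of
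Holmgren type, which needs gaps in one direction only.

Our lower bounds are much weaker than the constant ones available in the cases
(b) and (c). We do not prove that semiclassical measures have full support, and
we obtain no rate in~\eqref{eq:reg}.

\section{Subharmonic preliminaries}

\subsection{}
We count the constant $-\infty$ among the plurisubharmonic (psh) functions, and
denote the upper semi-continuous regularization by a star. The following facts
are standard, see~\cite[Sections~3.2, 3.4 and~4.1]{HorC}.

\begin{propA}
Consider psh functions on a connected complex manifold, having a common upper
bound on each compact set.

{\rm(a)} Every sequence $(\phi_j)$ of such functions has a subsequence that
either tends to $-\infty$ locally uniformly, or converges in $L^1_{\rm loc}$ to
a psh function $\phi$.

{\rm(b)} If $\phi_j\to\phi$ in $L^1_{\rm loc}$ and $\phi$ is psh, then
$\limsup_j\sup_E\phi_j\le\sup_E\phi$ for every compact set $E$.

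{\rm(c)} If $I_1\supset I_2\supset\dots$ are families of such functions, then
$\lim_k\bigl(\sup_{\phi\in I_k}\phi\bigr)^*$ is psh.
\end{propA}

\subsection{}
We will twice pass from real points to complex ones.

\begin{lemma}\label{l:two}
Let $\phi$ be psh in the ball $B=\{|z|<r\}\subset\bC^n$. Then
\[
\sup_{|z|\le r/4}\phi\le\frac13\sup_{B\cap\bR^n}\phi+\frac23\sup_B\phi .
\]
\end{lemma}

\begin{proof}
Let $z=x+i\xi$, $|z|\le r/4$, $\xi\ne0$. Apply the two constants theorem to
$\zeta\mapsto\phi(x+\zeta\xi/|\xi|)$ in the half-disc $|\zeta|<r/2$,
$\im\zeta>0$. The harmonic measure of the diameter at the point $i|\xi|$ is at
least $1-\frac4\pi\arctan\frac12>\frac13$.
\end{proof}

\subsection{}
The next lemma is a form of Hopf's boundary principle.

\begin{lemma}\label{l:hopf}
Let $h$ be subharmonic in $\bC$, with $h(0)=0$ and $h(\zeta)\le(\re\zeta)^2$
everywhere. If $h\le0$ in a strip $0<\re\zeta<\rho$, then $h=0$ in this strip.
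\end{lemma}

\begin{proof}
Otherwise, $h<0$ in the strip by the maximum principle. Consider the half-disc
$D=\{|\zeta|<\rho/2,\ \re\zeta>0\}$. We have $h\le0$ on $\partial D$, and
$h\le-\delta<0$ on an arc of $\partial D$ around the point $\rho/2$. Hence
$h\le-\delta\omega$ in $D$, where $\omega$ is the harmonic measure of the arc. By
reflection, $\omega(\zeta)=a\re\zeta+O(|\zeta|^2)$ with $a>0$. Therefore the mean
of $h$ over the circle $|\zeta|=\e$ is at most $-\delta a\e/\pi+O(\e^2)$. For
small $\e$ this is less than $h(0)$, which is impossible.
\end{proof}

\section{Gaussian windows}

\subsection{}\label{ss:rep}
Passing to a double cover, we assume that $\Gamma$ lies in
$G=SO_0(1,d+1)$. The oriented frame bundle is $\cX=\Gamma\backslash G$. The
invariant measures on $\cX$, $M$ and $S^d$ are normalized to have mass one.

Put $s=\frac d2+i\la$. Let $V$ be the space of smooth functions on the cone
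$\{b\in\bR^{d+2}\colon[b,b]=0,\ b_0>0\}$ that are homogeneous of degree $-s$,
and let $\pi(g)v(b)=v(g^{-1}b)$. Denote by $\|v\|$ and $\|v\|_m$ the $L^2$- and
$C^m$-norms of the function $\omega\mapsto v(1,\omega)$ on $S^d$. This is the
unitary spherical principal series. For $\zeta\in\cT$ put
$v_\zeta(b)=[\zeta,b]^{-s}$. Since $\re[\zeta,b]>0$, this vector depends
holomorphically on $\zeta$, and $\pi(g)v_\zeta=v_{g\zeta}$. Put
\[
o_t=(\cosh t,0,\dots,0,\sinh t),\qquad|\im t|<\pi/2 .
\]
Then $\tau(o_t)=|\im t|$. Each point of $\cT$ can be written as $go_{i\tau}$, and
also as $g'o_{-i\tau}$.

The right translates of the function $g\mapsto u(go_0)$ generate a copy of
$\pi$ in $L^2(\cX)$ (see~\cite{BR,KS} for this description of eigenfunctions
and of their continuation). That is, there are linear functionals $f_g$ on $V$,
$g\in\cX$, such that
\begin{equation}\label{eq:f}
f_{gg'}(v)=f_g(\pi(g')v),\qquad f_g(v_{o_0})=u(go_0),\qquad
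\int_\cX|f_g(v)|^2\,\rd g=\|v\|^2 .
\end{equation}
The Lie algebra of $G$ acts on $C^\infty(S^d)$ by first order operators with
coefficients $O(\la)$. So the Sobolev inequality on the compact manifold $\cX$
gives, with some $m=m(d)$,
\begin{equation}\label{eq:sob}
|f_g(v)|\le C\la^m\|v\|_m,\qquad g\in\cX .
\end{equation}
The holomorphic extension of $u$ is given by $u(g\zeta)=f_g(v_\zeta)$. Since
$|\arg[o_{i\tau},b]|\le\tau$, we get, for every $\tau_0<\pi/2$,
\begin{equation}\label{eq:upper}
|u(\zeta)|\le C(\tau_0)\la^{2m}e^{\la\tau(\zeta)},\qquad\tau(\zeta)\le\tau_0 .
\end{equation}

\subsection{}
For $y\in\bR^d$ we write $v(y)$ for the value of $v$ at the point
$\bigl(\frac{1+|y|^2}2,y,\frac{1-|y|^2}2\bigr)$. Then $\|v\|$ is a constant
multiple of the norm in $L^2(\bR^d)$. Schwartz functions on $\bR^d$ belong to
$V$, and by~\eqref{eq:sob},
\begin{equation}\label{eq:temp}
|f_g(v)|\le C\la^C\,\|v\|_{\mathcal S},\qquad g\in\cX,
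\end{equation}
where $\|\cdot\|_{\mathcal S}$ is a fixed Schwartz seminorm.

The group $G$ contains the rotations $k\in SO(d)$, acting by $v(k^{-1}y)$, and
elements $n_x$, $a_r$, $\bar n_\xi$ ($x,\xi\in\bR^d$, $r>0$), acting by
\begin{gather*}
\pi(n_x)v(y)=v(y-x),\qquad\pi(a_r)v(y)=r^{-s}v(y/r),\\
\pi(\bar n_\xi)v(y)=J^{-s}\,v\Bigl(\frac{y-|y|^2\xi}J\Bigr),\qquad
J=1-2\xi\cdot y+|\xi|^2|y|^2 .
\end{gather*}
They satisfy
\begin{equation}\label{eq:comm}
n_xa_r=a_rn_{x/r},\qquad\bar n_\xi a_r=a_r\bar n_{r\xi}.
\end{equation}
Put $A=\{a_r\}$. For a subspace $L\subset\bR^d$ we have the abelian groups
$N_L=\{n_x\colon x\in L\}$ and $\bar N_L=\{\bar n_\xi\colon\xi\in L\}$. We write
$N$ for $N_{\bR^d}$, and $N_\nu$, $\bar N_\nu$ when $L=\bR\nu$.

\subsection{}
For $\kappa>0$ and $x,\xi\in\bR^d$, introduce the window
\[
w^\kappa_{x,\xi}(y)=\exp\bigl(-\la\kappa|y-x|^2+2i\la\,\xi\cdot(y-x)\bigr),
\]
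and put $W^\kappa(g;x,\xi)=f_g(w^\kappa_{x,\xi})$. By~\eqref{eq:temp} and
translation,
\begin{equation}\label{eq:Wb}
|W^\kappa(g;x,\xi)|\le C(\kappa)\,\la^C(1+|\xi|)^C .
\end{equation}
Let $\psi^\kappa(g;x,\xi)\in[0,\infty]$ be the supremum of the real numbers $c$
such that
\[
|W^\kappa|\le e^{-c\la_j}\quad\text{in some fixed neighbourhood of }(g,x,\xi),
\text{ for all large }j .
\]
This function is lower semi-continuous in $(g,x,\xi)$. By~\eqref{eq:f},
\begin{equation}\label{eq:cov}
\begin{aligned}
\psi^\kappa(gn_{x'};x,\xi)&=\psi^\kappa(g;x+x',\xi),\\
\psi^\kappa(ga_r;x,\xi)&=\psi^{\kappa/r^2}(g;rx,\xi/r),\\
\psi^\kappa(gk;x,\xi)&=\psi^\kappa(g;kx,k\xi).
\end{aligned}
\end{equation}

\begin{lemma}\label{l:psi}
{\rm(i)} The function $|\xi|^2/\kappa-\psi^\kappa(g;x,\xi)$ is psh in
$z=x+i\xi/\kappa$.

{\rm(ii)} If $\kappa<\kappa'$, then
$\displaystyle\psi^\kappa(g;x,\xi)\ge\inf_{x'}\bigl[\psi^{\kappa'}(g;x',\xi)+\kappa|x-x'|^2\bigr]$.

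{\rm(iii)} If $\kappa>\kappa'$, then
$\displaystyle\psi^\kappa(g;x,\xi)\ge\inf_{\xi'}\bigl[\psi^{\kappa'}(g;x,\xi')+|\xi-\xi'|^2/\kappa\bigr]$.

{\rm(iv)} Whether $\psi^\kappa(g;x,\xi)$ vanishes does not depend on $\kappa$.
\end{lemma}

\begin{proof}
(i) The function
\begin{equation}\label{eq:entire}
e^{\la|\xi|^2/\kappa}\,W^\kappa(g';x,\xi)=f_{g'}\bigl(e^{-\la\kappa(y-z)\cdot(y-z)}\bigr)
\end{equation}
is entire in $z$. Apply Proposition~A(c), taking for $I_k$ the logarithms of the
moduli of these functions, divided by $\la_j$, with $j\ge k$ and with $g'$
within distance $1/k$ of $g$.

(ii) Define $\kappa''>\kappa$ by $1/\kappa=1/\kappa'+1/\kappa''$. Then
\[
w^\kappa_{x,\xi}=\Bigl(\frac{\la(\kappa'+\kappa'')}\pi\Bigr)^{d/2}
\int e^{-\la\kappa''|x'-x|^2+2i\la\xi\cdot(x'-x)}\,w^{\kappa'}_{x',\xi}\,\rd x' ,
\]
and therefore
\[
|W^\kappa(g;x,\xi)|\le C\la^{d/2}\int e^{-\la\kappa|x'-x|^2}\,|W^{\kappa'}(g;x',\xi)|\,\rd x' .
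\]
Fix $(g,x,\xi)$ and a number $c$ less than the infimum in (ii). By
\eqref{eq:Wb}, the exterior of a large ball contributes $O(e^{-c\la})$. Cover the
ball by finitely many neighbourhoods from the definition of $\psi^{\kappa'}$.
We see that on the ball the integrand is at most $e^{-c\la}$ for large $j$. Both
bounds are uniform for parameters close to $(g,x,\xi)$. Hence
$\psi^\kappa(g;x,\xi)\ge c$.

(iii) Argue in the same way, starting from the identity
\[
w^\kappa_{x,\xi}=\Bigl(\frac\la{\pi a}\Bigr)^{d/2}
\int e^{-\la|\xi'-\xi|^2/a}\,w^{\kappa'}_{x,\xi'}\,\rd\xi',\qquad a=\kappa-\kappa'<\kappa .
\]

(iv) If $\psi^{\kappa'}$ is positive at a point, then it has a positive lower
bound nearby. So the infima in (ii) and (iii) are positive.
\end{proof}

\subsection{}\label{ss:spec}
\noindent{\bf Definition.}
The \emph{spectrum} of the sequence $(u_j)$ is the set
\[
\Sigma=\{g\in\cX\colon\psi^1(g;0,0)=0\}.
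\]

The spectrum is compact. By~\eqref{eq:cov} and Lemma~\ref{l:psi}(iv), it is
invariant under the right action of $A$ and of $SO(d)$. It is not empty.
Indeed, otherwise $|W^1(g;0,0)|\le e^{-c\la}$ on the whole of $\cX$, while by
\eqref{eq:f} the $L^2$-norm of this function is of order $\la^{-d/4}$.

By~\eqref{eq:cov}, a shift of the window in $x$ is the same as a shift of $g$
along $N$. For the frequency $\xi$ and the group $\bar N$ we have a substitute.
It is a special case of the invariance of the microsupport under analytic
changes of variables~\cite{Sj}, and we include the proof.

\begin{lemma}\label{l:freq}
If $g\bar n_\xi\notin\Sigma$, then $\psi^1(g;0,\xi)>0$.
\end{lemma}

\begin{proof}
Let $(g',x',\xi')$ be close to $(g,0,\xi)$. All estimates below are uniform in
these parameters. We have
\[
W^1(g';x',\xi')=f_{\tilde g}(\tilde w),\qquad
\tilde g=g'n_{x'}\bar n_{\xi'},\quad\tilde w=\pi(\bar n_{-\xi'})w^1_{0,\xi'} .
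\]
Since $\tilde g$ is close to $g\bar n_\xi$, Lemma~\ref{l:psi}(iv) provides
$\e,c>0$ such that, for large $j$,
\begin{equation}\label{eq:near}
|W^{1/4}(\tilde g;0,\eta)|\le e^{-c\la},\qquad|\eta|\le\e .
\end{equation}
Put $J=1+2\xi'\cdot y+|\xi'|^2|y|^2$. Then
$\tilde w=e^{-\la|y|^2/4}J^{-d/2}e^{\la S}$, where
\[
S(y)=\frac{|y|^2}4-\frac{|y|^2}J
+i\Bigl(\frac{2(\xi'\cdot y+|\xi'|^2|y|^2)}J-\log J\Bigr).
\]
The function $S$ extends holomorphically to a neighbourhood of the origin, and
$S(0)=0$, $\nabla S(0)=0$. In a small real ball around the origin,
$\frac12\le J\le2$ and $\re S\le-|y|^2/4$. Fix a smooth function $\chi$
supported in this ball and equal to $1$ near the origin.

The vector $\pi(\bar n_{\xi'})\bigl((1-\chi)\tilde w\bigr)$ is the Gaussian
$w^1_{0,\xi'}$ smoothly cut off away from the origin. By~\eqref{eq:f}
and~\eqref{eq:temp}, $f_{\tilde g}((1-\chi)\tilde w)$ is exponentially small. For
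the remaining part, Fourier inversion gives
\begin{gather*}
f_{\tilde g}(\chi\tilde w)=\int B(\eta)\,W^{1/4}(\tilde g;0,\eta)\,\rd\eta,\\
B(\eta)=(\la/\pi)^d\int\chi J^{-d/2}e^{\la(S(y)-2i\eta\cdot y)}\,\rd y .
\end{gather*}
Integration by parts shows that $|B(\eta)|\le C_n\la^d(1+|\eta|)^{-n}$ for every
$n$. In view of \eqref{eq:Wb} and~\eqref{eq:near}, it remains to check that
$|B(\eta)|\le Ce^{-c'\la}$ for $|\eta|\ge\e$, with some $c'>0$. The geometric
mean of the two bounds for $B$ then takes care of the region $|\eta|\ge\e$.

Put $\theta=\eta/|\eta|$. Take a cube of fixed small size, centred at the
origin, with an edge parallel to $\theta$, on which $\chi=1$. Outside the cube
the integrand is exponentially small. Inside, we use Cauchy's theorem to shift
each segment parallel to $\theta$ by $-i\delta\theta$. For
$0\le\delta'\le\delta$, the real part of $S-2i\eta\cdot y$ at the point
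$y-i\delta'\theta$ is at most
\[
-\tfrac14|y|^2+C\delta'(|y|+\delta')-2\delta'\e\le-\tfrac18|y|^2-\delta'\e ,
\]
provided that $\delta$ is small enough. This is bounded above by a negative
constant, both on the shifted segment and on the two pieces joining it to the
original one.
\end{proof}

\subsection{}
Next, we relate the windows to the values of $u$ in the tube.

\begin{lemma}\label{l:hankel}
Suppose that, for some $c>0$ and all large $j$, we have
$|u_j|\le e^{(\pi/4-c)\la_j}$ in a fixed neighbourhood of the point
$go_{-i\pi/4}$. Then $g\notin\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the contour consisting of the right half of the unit circle
and of the two rays $-\rho\pm i(1+\rho)$, $\rho\ge0$, oriented upwards. On it,
$|Y|\ge1$ and $|\arg Y|\le3\pi/4$. Hankel's formula for Euler's function
$\mathbf\Gamma$ gives
\[
e^{-\la|y|^2}=\frac{\mathbf\Gamma(s)\la^{1-s}}{2\pi i}
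\int_{\mathcal H}e^{\la Y}(Y+|y|^2)^{-s}\,\rd Y .
\]
For $t=t(Y)=-\frac12\log Y$ we have $(Y+|y|^2)^{-s}=2^{-s}Y^{-s/2}v_{o_t}(y)$.
The norms $\|v_{o_t}\|_m$ grow polynomially along $\mathcal H$, so we may apply
$f_{g'}$ under the integral sign:
\[
W^1(g';0,0)=\frac{\mathbf\Gamma(s)\la^{1-s}2^{-s}}{2\pi i}
\int_{\mathcal H}e^{\la Y}Y^{-s/2}\,u(g'o_{t(Y)})\,\rd Y .
\]
Here $|\mathbf\Gamma(s)|\le C\la^{d/2}e^{-\pi\la/2}$,
$|Y^{-s/2}|\le e^{\la\arg Y/2}$, and $\tau(o_{t(Y)})=\frac12|\arg Y|$. By
\eqref{eq:upper}, the integrand, together with the factor in front of the
integral, is at most $C\la^Ce^{\la Q(Y)}$, where
\[
Q(Y)=\re Y+\max(\arg Y,0)-\pi/2 .
\]

We have $Q(i)=0$, and $Q<0$ elsewhere on $\mathcal H$. On the upper quarter of
the circle this is the inequality $\cos\theta<\pi/2-\theta$. On the upper ray it
is $\arctan\frac\rho{1+\rho}<\rho$. In the lower half-plane, $Q\le1-\pi/2$. Also,
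$Q\le\re Y+\pi/4$ on $\mathcal H$. Since $t(i)=-i\pi/4$, the assumption gives an
additional exponentially small factor for $Y$ near $i$ and $g'$ near $g$. Thus
$|W^1(g';0,0)|\le e^{-c'\la}$ for $g'$ near $g$ and large $j$, with some $c'>0$.

The same bound then holds for $W^1(g';x,0)=W^1(g'n_x;0,0)$, for small $x$ and
$g'$ in a smaller neighbourhood. Let $F$ be the entire
function~\eqref{eq:entire} with $\kappa=1$. In the ball $|z|<r$, with $r$ small,
$\la^{-1}\log|F|$ is at most $r^2+o(1)$, and at the real points it is at most
$-c'$. If $r^2<c'/2$, Lemma~\ref{l:two} shows that $F$ is exponentially small
for $|z|\le r/4$. Hence $\psi^1(g;0,0)>0$.
\end{proof}

\section{One-sided gaps in the spectrum}

\subsection{}
A unit vector $\nu$ is an \emph{exterior normal} to a closed set
$E\subset\bR^d$ at a point $x_0\in E$ if, for some $\rho>0$, the open ball
$B(x_0+\rho\nu,\rho)$ does not meet $E$. For $g\in\cX$, put
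\[
\Sigma_g=\{x\in\bR^d\colon gn_x\in\Sigma\},
\]
and let $\Omega(g)$ be the set of limit points of $ga_r$ as $r\to\infty$. By
\eqref{eq:comm}, $\Omega(gn_x)=\Omega(g)$ for every $x$.

The following lemma is the main step. Its last lines follow the proof of
Kashiwara's ``watermelon'' form of Holmgren's theorem given by
Sj\"ostrand~\cite{Sj}. That theorem concerns a distribution which vanishes on
one side of a hypersurface. We know only that our distribution is exponentially
small there, at an unspecified rate and for frequencies close to zero. However,
a very wide window cannot tell such smallness from vanishing, and the geodesic
flow supplies gaps in frequency at the matching small scales.

\begin{lemma}\label{l:main}
Let $\nu$ be an exterior normal to $\Sigma_g$ at some point. Then
$\Omega(g)\bar N_\nu\subset\Sigma$.
\end{lemma}

\begin{proof}
Replacing $g$ by $gn_{x_0}$, we assume that $g\in\Sigma$ and that $\Sigma_g$ does
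not meet $B(\rho\nu,\rho)$. Suppose that the conclusion fails. Then there are
$R_k\to0$, $g'\in\cX$ and $\beta\in\bR$ such that
\[
ga_{1/R_k}\to g',\qquad g'\bar n_{\beta\nu}\notin\Sigma .
\]
We write $R=R_k<1$, and put
\[
\Psi_k(x,\xi)=\frac1R\,\psi^R(g;x,R\xi),\qquad
\Psi=-\lim_{k\to\infty}\Bigl(\sup_{l\ge k}(-\Psi_l)\Bigr)^* .
\]
By Lemma~\ref{l:psi}(i) and (iv), the function $|\xi|^2-\Psi_k$ is psh in
$x+i\xi$, and $\Psi_k\ge0=\Psi_k(0,0)$. By Proposition~A(c), $\Psi$ has the same
properties. We claim that, for some $c>0$,
\begin{align}
\Psi(t\nu,\xi)&\ge t^2,&&0<t<\rho,\ \xi\in\bR^d,\label{eq:pos}\\
\Psi(x,\beta\nu)&\ge c^2,&&x\in\bR^d.\label{eq:fr}
\end{align}

To prove~\eqref{eq:pos}, fix $0<\e<t'<t$. The closed ball
$\overline B(t\nu,t')$ is disjoint from $\Sigma_g$. By~\eqref{eq:cov},
$\psi^1(g;x',0)>0$ for $x'$ in this ball. By semi-continuity and compactness,
there is $c_1>0$ such that
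\[
\psi^1(g;x',\xi')\ge c_1,\qquad x'\in\overline B(t\nu,t'),\quad|\xi'|\le c_1 .
\]
Let $|x-t\nu|\le\e$ and $|\xi|\le c_1/R$. Lemma~\ref{l:psi}(ii) with $\kappa=R$,
$\kappa'=1$ gives
\[
\Psi_k(x,\xi)\ge\min\bigl(c_1/R,\ (t'-\e)^2\bigr).
\]
Letting $k\to\infty$, we get $\Psi(t\nu,\xi)\ge(t'-\e)^2$ for all $\xi$. Now let
$\e\to0$ and $t'\to t$.

To prove~\eqref{eq:fr}, note that $\psi^1(g';0,\beta\nu)>0$ by
Lemma~\ref{l:freq}. By semi-continuity, there is $c>0$ such that, for large $k$,
\[
\psi^1(ga_{1/R};x,\xi)\ge c,\qquad|x|\le c,\quad|\xi-\beta\nu|\le2c .
\]
By~\eqref{eq:cov}, this means that
\[
\psi^{R^2}(g;x,R\xi)\ge c,\qquad|x|\le c/R,\quad|\xi-\beta\nu|\le2c .
\]
Lemma~\ref{l:psi}(iii) with $\kappa=R$, $\kappa'=R^2$ now gives
\[
\Psi_k(x,\xi)\ge\min(c/R,\ c^2),\qquad|x|\le c/R,\quad|\xi-\beta\nu|\le c ,
\]
and \eqref{eq:fr} follows as $k\to\infty$.

Finally, we restrict to the complex line $\bC\nu$. The function
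\[
h(t+i\sigma)=t^2-\Psi(t\nu,\sigma\nu)
=\bigl(\sigma^2-\Psi(t\nu,\sigma\nu)\bigr)+\re(t+i\sigma)^2
\]
is subharmonic, $h(0)=0$, and $h\le t^2$. By~\eqref{eq:pos}, $h\le0$ in the strip
$0<t<\rho$. By~\eqref{eq:fr}, $h(t+i\beta)<0$ for small $t>0$. This contradicts
Lemma~\ref{l:hopf}.
\end{proof}

\subsection{}
We also need the simplest case of Bony's invariance theorem~\cite{Bony}.

\begin{lemma}\label{l:bony}
Let $E\subset\bR^d$ be a non-empty closed set, all of whose exterior normals lie
in a subspace $L$. Then $E+L^\perp=E$.
\end{lemma}

\begin{proof}
Put $D(x)=\operatorname{dist}(x,E)^2$. If $x_0\in E$ is a point nearest to $x$,
then $x-x_0\in L$. Hence, for $y\in L^\perp$,
\[
D(x+y)\le|x+y-x_0|^2=D(x)+|y|^2 .
\]
By symmetry, $|D(x+y)-D(x)|\le|y|^2$. So $D$ is constant along $L^\perp$.
\end{proof}

\section{Proof of Theorem~\ref{t:gaps}}\label{s:nogaps}

\subsection{}
For $\nu\ne0$, the groups $N_\nu$, $A$ and $\bar N_\nu$ generate a copy of
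$SO_0(1,2)$, in which $A\bar N_\nu$ is a connected Borel subgroup. Such a
subgroup is epimorphic. Therefore a theorem of Mozes~\cite{M}, which rests on
Ratner's classification of invariant measures, gives the following.

\begin{propB}
Every probability measure on $\cX$ invariant under $A\bar N_\nu$ is also
invariant under $N_\nu$.
\end{propB}

\subsection{}
Let $L\subset\bR^d$ be a subspace of the largest dimension for which the set
\[
\{g\in\cX\colon g\bar N_L\subset\Sigma\}
\]
is not empty. The case $L=\{0\}$ is allowed. This set is compact and, by
\eqref{eq:comm}, invariant under the solvable group $A\bar N_L$. So it carries an
$A\bar N_L$-invariant ergodic probability measure $\mu$. Let $Z\subset\Sigma$ be
the support of $\mu$. Applying Proposition~B to each line in $L$, we see that
\begin{equation}\label{eq:Z}
Z\bar N_L=Z,\qquad ZN_L=Z .
\end{equation}

By Mautner's lemma, an $A$-invariant function in $L^2(\mu)$ is also
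$\bar N_L$-invariant. Hence $\mu$ is ergodic for $A$. By the ergodic theorem, we
can fix $g\in Z$ with $\Omega(g)=Z$.

Let $\nu$ be any exterior normal to $\Sigma_g$. By Lemma~\ref{l:main} and
\eqref{eq:Z},
\[
Z\bar N_{L+\bR\nu}=Z\bar N_L\bar N_\nu=Z\bar N_\nu\subset\Sigma .
\]
By the choice of $L$, this forces $\nu\in L$. Since $0\in\Sigma_g$,
Lemma~\ref{l:bony} shows that $L^\perp\subset\Sigma_g$, that is,
$gN_{L^\perp}\subset\Sigma$. Then
$ga_rN_{L^\perp}=gN_{L^\perp}a_r\subset\Sigma$ for all $r$, and passing to the
limit we get $ZN_{L^\perp}\subset\Sigma$. Using the second relation
in~\eqref{eq:Z}, we conclude that
\[
ZN=ZN_LN_{L^\perp}=ZN_{L^\perp}\subset\Sigma .
\]

Thus $\Sigma$ contains an orbit of the group $P=N\cdot SO(d)\cdot A$, which is
the stabilizer of a point on the sphere at infinity. Since $\Gamma$ is
cocompact, all its orbits on this sphere $G/P$ are dense. Equivalently, all
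orbits of $P$ in $\cX$ are dense. Therefore $\Sigma=\cX$. \hfill$\Box$

\section{Proof of Theorem~\ref{t:zeroes}}

Put $\phi_j=\la_j^{-1}\log|u_j|$. These functions are psh on $M_\bC$, and by
\eqref{eq:upper}, $\phi_j\le\tau+o(1)$ locally uniformly. Suppose that
\eqref{eq:reg} fails. By Proposition~A(a), after passing to a subsequence, either
$\phi_j\to-\infty$ locally uniformly, or $\phi_j\to\phi$ in $L^1_{\rm loc}$, where
$\phi$ is psh, $\phi\le\tau$, and $\phi<\tau$ at some point outside $M$. Let
$\Sigma$ be the spectrum of this subsequence.

In the first case, the assumption of Lemma~\ref{l:hankel} holds for every $g$.
In the second case, write the point in question as $go_{-i\tau_0}$ with
$0<\tau_0<\pi/2$. The function
\[
t\longmapsto\phi(go_t)-\tau(go_t)=\phi(go_t)+\im t
\]
is subharmonic (or identically $-\infty$) and non-positive in the strip
$-\pi/2<\im t<0$. It is negative at $-i\tau_0$, and hence everywhere in the
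strip. In particular, $\phi(go_{-i\pi/4})<\pi/4$. By the upper semi-continuity
of $\phi$ and Proposition~A(b), the assumption of Lemma~\ref{l:hankel} holds for
this $g$.

In both cases $\Sigma\ne\cX$, contrary to Theorem~\ref{t:gaps}. \hfill$\Box$

\section{Proof of Theorems~\ref{t:real} and~\ref{t:doubling}}

\subsection{Proof of Theorem~\ref{t:real}}
The function
\[
t\longmapsto\int_\cX\phi_j(go_t)\,\rd g
\]
is subharmonic in the strip $|\im t|<\pi/2$. By the invariance of $\rd g$, it
depends only on $\im t$. So it equals $m_j(\im t)$, where $m_j$ is convex.

The map $(g,\tau)\mapsto go_{i\tau}$ is a proper submersion of
$\cX\times(0,\pi/2)$ onto $M_\bC\setminus M$. Hence, by Theorem~\ref{t:zeroes},
$m_j(\tau)\to\tau$ in $L^1_{\rm loc}(0,\pi/2)$. By convexity, the convergence is
also pointwise there, and
\[
\int_M\phi_j=m_j(0)\ge2m_j(\tfrac12)-m_j(1)\longrightarrow0 .
\]
Since $\phi_j\le o(1)$ on $M$, it follows that $\int_M|\phi_j|\to0$. The second
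statement follows from Jensen's inequality:
\[
\frac1{\operatorname{vol}E}\int_E|u_j|^2\ge
\exp\Bigl(-\frac2{\operatorname{vol}E}\int_M\bigl|\log|u_j|\bigr|\Bigr).
\]
\hfill$\Box$

\subsection{Proof of Theorem~\ref{t:doubling}}
For $r$ bounded away from zero, the estimate follows from Theorem~\ref{t:real}
and \eqref{eq:upper}. To treat small $r$, write $p=go_0$ and consider
\[
F(z)=u\bigl(g(\sqrt{1+z\cdot z},\,z)\bigr)
\]
for small $z\in\bC^{d+1}$. In these coordinates, $\tau\le C|z|$, and the geodesic
ball $B(p,r)$ is the real ball of radius $\sinh r$. By Hadamard's theorem,
\[
\ell(t)=\la^{-1}\log\max_{|z|\le t}|F(z)|
\]
is a convex function of $\log t$.

Fix a small $t_0>0$. Uniformly in $g$, we have $\ell(2t_0)\le2Ct_0+o(1)$ by
\eqref{eq:upper}, and $\ell(t_0)\ge-o(1)$ by Theorem~\ref{t:real}. By convexity,
\[
\ell(2t)-\ell(t)\le\eta=2Ct_0+o(1),\qquad0<t\le t_0 .
\]
Let $t=\sinh r\le t_0/2$. By Lemma~\ref{l:two},
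\[
\la^{-1}\log\sup_{B(p,r)}|u|\ge3\ell(t/4)-2\ell(t)\ge\ell(t)-6\eta\ge\ell(4t)-8\eta .
\]
Since $\sinh2r\le4t$, we obtain
\[
\sup_{B(p,2r)}|u|\le e^{8\eta\la}\sup_{B(p,r)}|u| .
\]
As $t_0$ is arbitrarily small, the first statement follows.

If $u$ vanishes at $p$ to order $n$, then the ratio of the two suprema tends to
$2^n$ as $r\to0$. This gives the second statement. \hfill$\Box$

\end{document}
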